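\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\Z}{\mathcal Z}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Axial symmetry in dimension eleven]{Axial symmetry for stable solutions to the Allen--Cahn equation in dimension eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stable entire solutions of the Allen--Cahn equation with an asymptotically flat zero set are one-dimensional in $\R^N$ for $N\le10$, and counterexamples exist for $N\ge11$. We prove that every counterexample in $\R^{11}$ is axially symmetric, even across a hyperplane, and strictly monotone in the distances from the axis and from that hyperplane. Its zero set has two logarithmic ends, whose heights we determine up to $o(1)$. No regularity of the zero set and no energy bound are assumed, and the two wells may have different second derivatives.
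\end{abstract}
\maketitle

\section{Introduction and main result}

The subject of this paper is the structure of stable solutions of
\begin{equation}\label{ac}
 \Delta U=W'(U),\qquad -1<U<1\quad\text{in }\R^N,
\end{equation}
in the first dimension where several transition layers can remain attached to one hyperplane at infinity. We show that in this dimension one-dimensional symmetry is replaced by axial symmetry.

The potential $W\ge0$ is smooth, its only critical points are $-1,0,1$, and
\[
 W(\pm1)=0,\qquad W''(\pm1)=k_\pm^2,\quad k_\pm>0,\qquad W''(0)<0.
\]
Let $g$ be the increasing solution of $g''=W'(g)$ with $g(0)=0$ and $g(\pm\infty)=\pm1$, and put
\[
 \sigma=\int_\R g'^2\,dt,\qquad
 A_\pm=\lim_{t\to\pm\infty}e^{k_\pm|t|}\,(1-|g(t)|).
\]
A solution is stable if $\int(|D\varphi|^2+W''(U)\varphi^2)\ge0$ for all $\varphi\in C_c^1(\R^N)$. We write $N=n+1$ and $X=(x,z)\in\R^n\times\R$. Balls in $\R^N$ and $\R^n$ are denoted by $\B_r$ and $B_r$, the full gradient by $D$, and the gradient in $x$ by $\nabla$. The zero set $\Z=\{U=0\}$ is called \emph{asymptotically flat} if, after a rotation,
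\begin{equation}\label{flat}
 \liminf_{R\to\infty}\frac1R\sup\{|z|:(x,z)\in\Z\cap\B_R\}=0.
\end{equation}

The classification of stable solutions grew out of De Giorgi's conjecture. Following the work of Ghoussoub--Gui \cite{GG}, Ambrosio--Cabr\'e \cite{AC}, Savin \cite{Savin} and many others, it is now known that stable solutions are one-dimensional for $N\le7$. Liu--Luo--Wang--Wei--Wei--Wu \cite{LLW} proved this under the natural energy bound, and OpenAI \cite{OpenAI} proved it without that bound for the quartic potential. Gui--Jin--Liu--Wang--Wei--Zhao \cite{GJ1} then established the energy bound for general $W$ in every dimension.

In higher dimensions one-dimensionality fails in two ways. The first comes from minimal cones and begins at $N=8$, with the examples of Pacard--Wei \cite{PW}. The second is caused by the attraction between neighboring layers and is compatible with \eqref{flat}. By \cite[Proposition~5.4]{LLW}, it does not occur for $N\le10$. This threshold, which already appears in the estimates of Wang--Wei \cite{WW}, is sharp. Agudelo--del Pino--Wei \cite{ADW} built two-layer solutions from radial solutions of the Liouville equation, and globally stable examples were constructed in \cite{GJ2}, starting with two layers in $\R^{11}$.

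Much less was known about an arbitrary solution of the second kind. For $N=11$, it is shown in \cite[Section~5.2]{LLW}, under a bound on the tangential energy, that there are two layers and that certain logarithmic averages agree with those of the singular radial Liouville solution. These results leave open whether the zero set is even smooth outside a compact set. Our main result is the following.

\begin{theorem}\label{main}
Let $U$ be a stable solution of \eqref{ac} in $\R^{11}$ whose zero set is asymptotically flat. After a rigid motion, either $U=g(z)$, or there is a sign $s\in\{+,-\}$ such that
\[
 U(x,z)=u(|x|,z),\qquad u(r,-z)=u(r,z),
\]
\[
 s\,u_r>0\ \text{ for }r>0,\qquad s\,u_z<0\ \text{ for }z>0.
\]
In the second case the zeros with $r$ large are given by $z=\pm h(r)$, where
\begin{equation}\label{height}
 h(r)=\frac1{k_s}\log r+\frac1{2k_s}\log\frac{k_s^3A_s^2}{4\sigma}+o(1)
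 \qquad\text{as }r\to\infty.
\end{equation}
\end{theorem}

Both alternatives occur, by \cite{GJ2}. The statement fails for $N\ge12$, as one sees by adding a variable to a solution of the second type. In \cite[Proposition~5.8]{LLW}, the failure of the sheeting theorem in dimension eleven is traced to stable entire solutions with a planar blowdown. Theorem~\ref{main} applies to all of them.

The theorem is analogous to Schoen's characterization of the catenoid \cite{Schoen} and to the axial symmetry of index-one solutions in $\R^3$ due to Liu--Wang--Wei--Wu \cite{LWWW}. It is not a complete classification of stable solutions in $\R^{11}$. We say nothing about nonflat blowdowns, we do not treat finite Morse index, and we do not determine the set of all possible profiles $u$.

The proof has two parts. In the first, we show that the interaction between the layers, rescaled about any sequence of centers, converges to zero or to a stable solution of the Liouville equation in $\R^{10}$. The singular solution of that equation attains the Hardy constant, and this identifies the limit at infinity. A decay estimate then confines all irregular zeros to a compact set.

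In the second part, we count the Jacobi fields generated by translations and horizontal rotations. These motions form a Lie algebra of dimension $56$, while the limiting equations leave room for at most $14$ independent fields. The stabilizer of $U$ is therefore so large that it must be a copy of $\mathfrak{so}(10)$. The count requires no rate of convergence and no prior knowledge of the axis. Deducing symmetry from the behavior of rotational Jacobi fields goes back to Simon--Solomon \cite{SS}.

We rely on several results of \cite{LLW}, each stated where it is used. Section~\ref{sec2} concerns the tangential energy and the zero set, and Section~\ref{sec3} the Liouville limit. Jacobi fields are studied in Section~\ref{sec4}, and the theorem is proved in Section~\ref{sec5}.

\section{Tangential energy and exceptional zeros}\label{sec2}

We first turn \eqref{flat} into a quantitative bound for $\nabla U$. We then describe the zero set away from a sparse exceptional set, with estimates that are uniform in the center.

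\subsection{The tangential energy bound}
Let $U$ be a stable solution of \eqref{ac}. By \cite[Lemma~4.5]{LLW} and interior estimates, $\Z\ne\varnothing$ and
\begin{equation}\label{decay}
 1-|U|+|D^iU|\le C_ie^{-c\dist(X,\Z)}\qquad(i\ge1).
\end{equation}
We assume $U(0)=0$. The ratio
\[
 M(P,r)=\frac1{\sigma|B_r|}\int_{\B_r(P)}\Bigl(\frac12|DU|^2+W(U)\Bigr)
\]
is nondecreasing in $r$ \cite{Modica}. Its limit $Q$ is independent of $P$, and it is finite by \cite[Theorem~1.1]{GJ1}. If $P\in\Z$ and $r\ge1$, then $M(P,r)\ge c>0$.

If $r_j\to\infty$, the normalized energy measures of $U(P_j+r_j\,\cdot)$ subconverge to the weight of a stationary integral varifold \cite{HT}. When the rescaled integrals of $|\nabla U|^2$ tend to zero, this varifold is a union of horizontal hyperplanes \cite[proof of Proposition~3.11]{LLW}. If also $M(P_j,tr_j)\to Q$ for all $t>0$, it must be $\{z=0\}$ with multiplicity $Q$.

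\begin{proposition}\label{tang}
Let $n\ge2$, and let $U$ be a stable solution satisfying \eqref{flat}. Then
\begin{equation}\label{morrey}
 \int_{\B_R(P)}|\nabla U|^2\le CR^{n-2}\qquad\text{for all }P\in\R^{n+1},\ R\ge1.
\end{equation}
\end{proposition}

\begin{proof}
For a unit vector $e$, let $E(R,e)$ be $R^{-n}$ times the integral of $|DU|^2-(e\cdot DU)^2$ over the centered cylinder with axis $e$ whose radius and half-height are $64R$. Along the radii in \eqref{flat}, a blowdown is a cone supported in $\{z=0\}$, by \eqref{decay}. Hence $\liminf_{R\to\infty}E(R,e_{n+1})=0$.

We claim that there are $\theta\in(0,1)$ and $C_0,\varepsilon_1,R_1>0$ such that, if $R\ge R_1$ and $1/R<E(R,e)\le\varepsilon_1$, some unit vector $e^+$ satisfies
\begin{equation}\label{step}
 |e^+-e|\le C_0E(R,e)^{1/2},\qquad E(\theta R,e^+)\le\tfrac18E(R,e).
\end{equation}
Consider a sequence with $R_j\to\infty$ and $1/R_j<E_j=E(R_j,e_j)\to0$. The rescalings converge to a hyperplane of multiplicity $Q$, and $M\le Q$. In this situation \cite[Proposition~3.19]{LLW} provides $\theta$ and $C_0$, independent of the sequence, with the following alternative along a subsequence. Either \eqref{step} holds, or the limit at the radii $R_j\sqrt{E_j}$ is a union of parallel hyperplanes in which the one through the origin has multiplicity less than $Q$. The latter is impossible, since $R_j\sqrt{E_j}\to\infty$ and every blowdown is a cone of density $Q$. The claim follows by contradiction.

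Start from $e_0=e_{n+1}$ and a large $\rho_0$ with $E_0=E(\rho_0,e_0)\le\varepsilon_1$. Put $\rho_i=\theta^i\rho_0$ and $E_i=E(\rho_i,e_i)$. Take $e_{i+1}=e_i^+$ if $E_i>1/\rho_i$, and $e_{i+1}=e_i$ otherwise. As long as $\rho_i$ exceeds a fixed constant, induction gives
\[
 E_i\le\max\{8^{-i}E_0,\ \theta^{1-n}/\rho_i\},\qquad
 |e_i-e_0|\le C\bigl(E_0^{1/2}+\rho_i^{-1/2}\bigr).
\]
Letting $\rho_0\to\infty$ with $E_0\to0$, we find $R^{-n}\int_{\B_R}|\nabla U|^2\le C/R$ for large $R$.

Now apply \cite[Proposition~3.12]{LLW}, with exponent $\gamma=3/4$, to $U(R\,\cdot)$. It states that if $E=o(1)$ bounds $R^{-n}\int_{\B_{4R}}|\nabla U|^2$, then
\[
 \int_{\B_{2t}(P)}|\nabla U|^2\le CER^{1/2}t^{n-1/2}+Ct^{n-2}
\]
for $P\in\B_R$ and $C\max\{RE^2,1\}\le t\le R$. We take $E=C/R$ and let $R\to\infty$ with $P$ and $t$ fixed.
\end{proof}

From now on $n=10$, $k=k_+$ and $A=A_+$. If a solution $V$ has exactly two zeros $h_1(x)<h_2(x)$ on the vertical line over $x$, we define its \emph{interaction} by
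\[
 a_V(x)=\frac{4k^3A^2}{\sigma}\,e^{-k(h_2(x)-h_1(x))}.
\]
On all other lines we put $a_V=0$. The next statement is proved in \cite[Section~5.2]{LLW}; see Proposition~5.6 there and the discussion following its proof.

\begin{proposition}[\cite{LLW}]\label{known}
Let $V$ be a stable solution in $\R^{11}$ with $V(0)=0$ and finite density, satisfying \eqref{morrey}. If $V\ne g(\pm z)$, its density is two. If moreover $V<0$ far below its zero set, there is an open set $\Omega_0\subset\R^{10}$ over each point of which $V$ has exactly two zeros, both with $V_z\ne0$, and
\[
 \lim_{R\to\infty}\frac1{\log R}\int_{\Omega_0\cap\{1<|x|<R\}}a_V|x|^{-8}\,dx=16\,|\mathbb S^9|.
\]
\end{proposition}

Integrating by parts in the radius, we deduce
\begin{equation}\label{lower}
 \limsup_{r\to\infty}r^{-8}\int_{\Omega_0\cap B_r}a_V\ge\Theta_*:=2|\mathbb S^9|.
\end{equation}

For the rest of the paper, $U$ satisfies the hypotheses of Theorem~\ref{main} and is not one-dimensional. Thus \eqref{morrey} holds and $Q=2$. Replacing $(U,W)$ by $(-U,W(-\,\cdot))$ if necessary, we assume $U<0$ far below $\Z$. This corresponds to $s=+$. We write $a=a_U$.

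\subsection{The zero set away from the exceptional zeros}
For small $\delta>0$, let $\mathcal E_\delta$ be the closed set of zeros $P$ with
\[
 \min_\pm\|U(P+\cdot)-g(\pm z)\|_{C^2(\B_{2/\delta})}\ge\delta.
\]
We take $\delta$ so small that $0\in\mathcal E_\delta$. Let $d_\delta(x)$ be the distance from $x$ to the horizontal projection of $\mathcal E_\delta$. The symbol $\omega$ denotes quantities that tend to zero with $\delta$. For functions of $(x,z)$, the symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R,dz)$, so their values are functions of $x$.

\begin{lemma}\label{exc}
\textup{(i)} If $P_j\in\mathcal E_\delta$ and $r_j\to\infty$, the energy measures of $U(P_j+r_j\,\cdot)$ converge to $\{z=0\}$ with multiplicity two.

\textup{(ii)} If $P=(x_P,z_P)\in\mathcal E_\delta$, then $\Z\subset\{|z-z_P|\le|x-x_P|+C_\delta\}$.

\textup{(iii)} For all $y$ and $r,L\ge1$, we have $|B_r(y)\cap\{d_\delta\le L\}|\le C_{\delta,L}\,r^6$.
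\end{lemma}

\begin{proof}
A limit of $U(P_j+\cdot)$ differs from $g(\pm z)$, so it has density two by Proposition~\ref{known}. Monotonicity then gives $M(P_j,tr_j)\to2$ for every $t>0$, which proves (i). If (ii) failed, we would rescale by the distance from $P_j$ to an offending zero. The lower bound for $M$ at that zero would produce mass away from $\{z=0\}$, contrary to (i).

Put $J=|D\nabla U|^2-|D|\nabla U||^2$. By \cite[Lemma~4.3]{LLW}, the integral of $J$ over a ball of fixed radius about any point of $\mathcal E_\delta$ is at least $c_\delta>0$. Stability gives $\int J\eta^2\le\int|\nabla U|^2|D\eta|^2$, so $\int_{\B_R(P)}J\le CR^6$ by \eqref{morrey}. Hence $\mathcal E_\delta\cap\B_R(P)$ is covered by $C_\delta R^6$ unit balls. By (ii), the exceptional zeros over $B_{r+L}(y)$ lie in one ball of radius $C_{\delta,L}r$. This proves (iii).
\end{proof}

\begin{lemma}\label{columns}
For small $\delta$ there is $L_\delta$ such that, over $\mathcal O_\delta=\{d_\delta>L_\delta\}$, the zero set consists of two smooth graphs $h_1<h_2$ with
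\begin{equation}\label{dist}
 h_2-h_1\ge1/\delta,\qquad|\nabla h_i|\le C\delta,\qquad
 \dist((x,z),\Z)\ge\tfrac18\min_i|z-h_i(x)|.
\end{equation}
Moreover, for all $y\in\R^{10}$ and $r\ge1$,
\begin{equation}\label{colmorrey}
 \int_{B_r(y)}\|\nabla U\|^2\,dx\le Cr^8.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=d_\delta(x)\ge C_\delta$, and let $P\in\mathcal E_\delta$ realize this distance. No zero over $B_d(x)$ is exceptional, and these zeros have bounded height by Lemma~\ref{exc}(ii). They therefore form a finite number $\ell$ of ordered graphs, with slopes at most $C\delta$ and gaps at least $1/\delta$.

Suppose $\ell\ge1$, and put $t=\min_i|z-h_i(x)|$. A zero over $B_d(x)$ is at distance at least $t/\sqrt2$ from $(x,z)$. Any other zero is at distance at least $\max\{d,(t-4d)/\sqrt2\}\ge t/8$, again by Lemma~\ref{exc}(ii). This proves the last inequality in \eqref{dist}. By \eqref{decay}, the energy on the line over $x$ is then $\ell(\sigma+\omega)$. If $\ell=0$, this energy tends to zero as $d\to\infty$. On the other hand, by Lemma~\ref{exc}(i)--(ii) and \eqref{decay}, its average over $B_{d/2}(x)$ tends to $2\sigma$. Thus $\ell=2$ when $\delta$ is small and $d$ is large.

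For \eqref{colmorrey}, fix one such $\delta$ and assume $r\ge L_\delta$. If $d_\delta(y)\le2r$, the zeros over $B_r(y)$ lie in a ball of radius $Cr$. Otherwise they lie in two such balls. We use \eqref{morrey} on fixed multiples of these balls. The remaining integral is exponentially small, by \eqref{decay} together with Lemma~\ref{exc}(ii) or \eqref{dist}.
\end{proof}

By \eqref{decay} and \eqref{dist}, on each line over $\mathcal O_\delta$ the function $U$ is within $\omega$ of $g(z-h_1)+g(h_2-z)-1$ in $H^1(\R)$. Also $\|\nabla U\|+\|\nabla U_z\|\le\omega$ there.

\section{The Liouville limit}\label{sec3}

The goal of this section is to identify the interaction at infinity and to show that each $\mathcal E_\delta$ is bounded. Both facts follow from a compactness statement with moving centers.

\subsection{Compactness of the interaction}
On $\mathcal O_\delta$, the implicit function theorem gives smooth functions $f_1,f_2$ such that
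\[
 \phi=U-g(z-f_1)-g(f_2-z)+1
\]
is orthogonal to $g'(z-f_1)$ and $g'(f_2-z)$ on each line. As in \cite[proof of Proposition~4.6]{LLW},
\[
 |f_i-h_i|+\sup_z|\phi|+\|\phi\|\le\omega,\qquad|\nabla f|\le C\|\nabla U\|\le\omega.
\]
Put $b=k(f_2-f_1)$, $\tilde a=4k^3A^2\sigma^{-1}e^{-b}$ and $\Phi=\|\nabla\phi\|^2+\|\phi\|^2$. For such a decomposition on any open set, the following estimates are proved in \cite[Sections~4.3--4.4]{LLW}. For $\tau\in(0,1)$ and $\zeta\in C_c^1(\mathcal O_\delta)$,
\begin{gather*}
 \Delta b=\tilde a+e+\Div F,\qquad|F|\le\omega|\nabla f|,\qquad
 |e|\le(\omega+C\tau)|\nabla f|^2+C_\tau\Phi+\omega\tilde a,\\
 \int\tilde a\zeta^2\le(1+\omega+C\tau)\int|\nabla\zeta|^2
   +\int\bigl((\omega+C\tau)|\nabla f|^2+C_\tau\Phi\bigr)\zeta^2,\\
 \int\Phi\zeta^2\le\omega\int(|\nabla f|^2+\tilde a)\zeta^2+C\int\|\phi\|^2|\nabla\zeta|^2.
\end{gather*}
We insert the last line into the others and let $\tau$ tend to zero slowly with $\delta$. This yields
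\begin{equation}\label{toda}
 \int\tilde a\zeta^2\le(1+\omega)\int|\nabla\zeta|^2+\omega\int|\nabla f|^2\zeta^2,\qquad
 \int|e|\zeta^2\le\omega\int\bigl(|\nabla\zeta|^2+|\nabla f|^2\zeta^2\bigr).
\end{equation}

We call $w\in H^1_{\rm loc}(\R^{10})$ \emph{admissible} if $e^w\in L^1_{\rm loc}$ and, for all $\zeta\in C_c^1(\R^{10})$ and all balls,
\[
 -\Delta w=e^w,\qquad\int e^w\zeta^2\le\int|\nabla\zeta|^2,\qquad
 \int_{B_T(x)}|\nabla w|^2\le CT^8.
\]

\begin{proposition}\label{compact}
Let $y_j\in\R^{10}$ and $r_j\to\infty$. A subsequence of $a_j(x)=r_j^2a(y_j+r_jx)$ converges in $L^1_{\rm loc}$ either to zero or to $e^w$ with $w$ admissible.
\end{proposition}

\begin{proof}
Choose $\delta_j\to0$ so slowly that the constant in Lemma~\ref{exc}(iii), with $L=L_{\delta_j}+2$, is at most $r_j$. Let $\chi_j=\min\{1,(d_{\delta_j}-L_{\delta_j}-1)_+\}$. In the rescaled variables, on each fixed ball,
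\[
 |\{\chi_j\ne1\}|=O(r_j^{-3}),\qquad
 \int|\nabla\chi_j|^2+\int_{\{\chi_j\ne1\}}a_j=O(r_j^{-1}).
\]
On the rescaled set $\mathcal O_{\delta_j}$, put $w_j=\log(r_j^2\tilde a(y_j+r_j\,\cdot))$. Then $e^{w_j}/a_j\to1$ uniformly. By \eqref{colmorrey}, the integral of $|\nabla w_j|^2$ over the part of this set in $B_T(x)$ is at most $CT^8$ for large $j$. The same holds for the rescaled $|\nabla f|^2$. Testing \eqref{toda} with $\zeta\chi_j$, we see that $\chi_j^2e^{w_j}$ is bounded in $L^1_{\rm loc}$.

Next test \eqref{toda} with $\zeta\chi_jt_j$, where $t_j=\min\{(w_j)_+,m\}$. Since $t_j^2\le2e^{w_j}$,
\[
 \limsup_j\int e^{w_j}t_j^2\zeta^2\chi_j^2\le C_\zeta
\]
with $C_\zeta$ independent of $m$. Hence the $a_j$ are locally uniformly integrable.

Let $T_m$ denote truncation at $\pm m$. The functions $\chi_jT_m(w_j)$ are bounded in $H^1_{\rm loc}$, and the upper limits of their Dirichlet integrals are bounded independently of $m$. Along a subsequence, $w_j\to w$ almost everywhere, with values in $[-\infty,\infty)$. By Poincar\'e's inequality, either $w=-\infty$ almost everywhere or $w\in H^1_{\rm loc}$. In both cases $a_j\to e^w$ in $L^1_{\rm loc}$.

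In the second case, the set $\{|w_j|>m\}$ has locally small measure for large $m$. It follows that $\chi_j\nabla w_j\rightharpoonup\nabla w$ in $L^2_{\rm loc}$. We test the equation for $b$ with $\zeta\chi_j^2$ and the first inequality in \eqref{toda} with $\zeta\chi_j$. The terms containing $e$, $F$, $\omega$ or $\nabla\chi_j$ tend to zero, so $w$ is admissible.
\end{proof}

\subsection{Stable solutions of the Liouville equation}
For admissible $w$, put $\Theta_w(r)=r^{-8}\int_{B_r}e^w$. Stability shows that $\Theta_w\le C$. The first part of the next lemma is K.~Wang's decay estimate \cite{Wang12}. The second uses a monotonicity formula, as in \cite{WangToda}, and equality in Hardy's inequality. We include the short proofs.

\begin{lemma}\label{liouville}
There are $\theta\in(0,1/4)$ and $\varepsilon_0>0$ such that every admissible $w$ has the following properties.

\textup{(i)} If $\Theta_w(1)\le\varepsilon_0$, then $\Theta_w(\theta)\le\frac12\Theta_w(1)$.

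\textup{(ii)} If $\inf_{r>0}\Theta_w(r)>0$, then $e^w=16|x|^{-2}$.
\end{lemma}

\begin{proof}
Let $w_m=\min\{w,m\}$ and $\Psi=e^{w_m}(1+(w-m)_+)\le e^w$. Following Crandall--Rabinowitz \cite{CR}, we test stability with $e^{w_m/2}\zeta$ and the equation with $e^{w_m}\zeta^2$:
\begin{align*}
 \int e^{w+w_m}\zeta^2&\le\frac12\int e^{w_m}|\nabla w_m|^2\zeta^2+2\int e^{w}|\nabla\zeta|^2,\\
 \int e^{w_m}|\nabla w_m|^2\zeta^2&=\int e^{w+w_m}\zeta^2+\int\Psi\,\Delta(\zeta^2).
\end{align*}
Letting $m\to\infty$, we obtain
\begin{equation}\label{l2}
 \int_{B_{1/2}}e^{2w}\le C\Theta_w(1).
\end{equation}
In $B_{1/2}$, write $w=H+p$ with $H$ harmonic and $p\in H_0^1$. Then $p\ge0$. Since $e^H\le e^w$ is subharmonic, $e^H\le C\Theta_w(1)$ in $B_{1/4}$. The weak estimate for Newtonian potentials gives $|\{p>1\}|\le C\Theta_w(1)^{5/4}$. We split $B_\theta$ according to whether $p\le1$ and use \eqref{l2}:
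\[
 \Theta_w(\theta)\le C\theta^2\Theta_w(1)+C\theta^{-8}\Theta_w(1)^{9/8}.
\]
Choosing first $\theta$ and then $\varepsilon_0$ proves (i).

For (ii), set $v(t,\xi)=w(e^t\xi)+2t$ on $\R\times\mathbb S^9$. Then
\[
 v_{tt}+8v_t+\Delta_{\mathbb S^9}v+e^v=16.
\]
On intervals of unit length, $e^v$ and the gradient of $v$ are uniformly bounded in $L^2$. The means of $v$ on these intervals are bounded above. They are also bounded below. Otherwise a sequence of rescalings of $e^w$ would tend to zero locally in measure, hence in $L^1(B_1)$ by \eqref{l2}, against the hypothesis. Thus the translates of $v$ are bounded in $H^2_{\rm loc}$. The function
\[
 I(t)=\int_{\mathbb S^9}\Bigl(\frac12|\nabla_\xi v|^2-\frac12v_t^2-e^v+16v\Bigr)
\]
satisfies $I'=8\int_{\mathbb S^9}v_t^2$ and has bounded means. Therefore, as $t\to\pm\infty$, the translates subconverge in $H^1_{\rm loc}$ to solutions $v_\pm(\xi)$, and their exponentials converge in $L^1_{\rm loc}$.

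Integrating the equation gives $\int(e^{v_\pm}-16)=0$. Stability, tested with $|x|^{-4}\varphi(\xi)$ times long cutoffs in $t$, gives
\[
 \int_{\mathbb S^9}(e^{v_\pm}-16)\varphi^2\le\int_{\mathbb S^9}|\nabla_\xi\varphi|^2.
\]
Equality holds for $\varphi=1$. Taking the first variation there, we get $e^{v_\pm}=16$. Hence $I(+\infty)=I(-\infty)$, so $v_t=0$ and $e^v=16$.
\end{proof}

\subsection{The interaction at infinity}
We decrease $\varepsilon_0$ so that $\theta^{-8}\varepsilon_0<\Theta_*$, and put $\Theta(y,r)=r^{-8}\int_{B_r(y)}a$.

\begin{proposition}\label{infinity}
\textup{(i)} $R^2a(Rx)\to16|x|^{-2}$ in $L^1_{\rm loc}$ as $R\to\infty$.

\textup{(ii)} $\Theta(y_j,r_j)\to0$ whenever $r_j\to\infty$ and $r_j/|y_j|\to0$.

\textup{(iii)} Every $\mathcal E_\delta$ is bounded.
\end{proposition}

\begin{proof}
Let $0<\varepsilon\le\varepsilon_0$. By Proposition~\ref{compact} and Lemma~\ref{liouville}(i), there is $r_\varepsilon$ such that $\Theta(y,r)\le\varepsilon$ and $r\ge r_\varepsilon$ imply $\Theta(y,\theta r)\le\varepsilon$. Iterating,
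\begin{equation}\label{epsreg}
 \Theta(y,r)\le\varepsilon\quad\Longrightarrow\quad
 \Theta(y,t)\le\theta^{-8}\varepsilon\quad\text{for }r_\varepsilon\le t\le r.
\end{equation}
By \eqref{lower} and \eqref{epsreg}, $\Theta(0,r)>\varepsilon_0$ for all large $r$. Every limit in Proposition~\ref{compact} with $y_j=0$ therefore satisfies the hypothesis of Lemma~\ref{liouville}(ii). This proves (i).

By (i), there is $c_\varepsilon>0$ with $\Theta(y,c_\varepsilon|y|)\le\varepsilon$ for all large $|y|$. Now \eqref{epsreg} gives (ii), and also
\begin{equation}\label{far}
 \limsup_{|y|\to\infty}\Theta(y,t)\le\theta^{-8}\varepsilon_0<\Theta_*
 \qquad\text{for each }t\ge r_{\varepsilon_0}.
\end{equation}

Suppose that $P_j=(y_j,z_j)\in\mathcal E_\delta$ tends to infinity. Then $|y_j|\to\infty$ by Lemma~\ref{exc}(ii). Let $V$ be a limit of $U(P_j+\cdot)$. The zeros of all these translates lie in the fixed set $\{|z|\le|x|+C_\delta\}$, below which they are negative. Hence Proposition~\ref{known} applies to $V$. Over $x\in\Omega_0$, the translates eventually have exactly two zeros, and $a(y_j+x)\to a_V(x)$. By Fatou's lemma, \eqref{far} contradicts \eqref{lower}.
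\end{proof}

\section{Jacobi fields at infinity}\label{sec4}

We now derive limiting equations for the Jacobi fields that come from rigid motions. Splitting the exact field $U_z$ between the two layers gives compactness. The limiting potential is then read off from a conserved flux, so no further expansion of $U$ is needed.

Let $\mathcal L=\Delta-W''(U)$. Let $\mathfrak k$ be the Lie algebra of vector fields $K=(Sx+p,q)$ with $S\in\mathfrak{so}(10)$, $p\in\R^{10}$ and $q\in\R$. Put
\[
 \V=\{K\cdot DU:K\in\mathfrak k\}.
\]
Every $\psi\in\V$ solves $\mathcal L\psi=0$. It decays exponentially in $z$ together with its derivatives, locally uniformly in $x$. Interior estimates give
\begin{equation}\label{unit}
 \sup_z|D^i\psi(x,z)|+\|D^i\psi\|(x)\le C_i\sup_{B_1(x)}\|\psi\|.
\end{equation}

\subsection{Compactness}
By Proposition~\ref{infinity}(iii), each $\mathcal O_\delta$ contains the exterior of a ball. For large $|x|$ put
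\[
 m=\tfrac12(h_1+h_2),\qquad v=1-U,\qquad\beta(x)=v(x,m(x)).
\]
The derivatives of $m$ are bounded, and $\beta\to0$ at infinity. Since $\Delta v=k^2v+O(v^2)$ and $\Delta(v^2)\ge2v\Delta v$, we can fix $C_1$ and $v_0\le1/(2C_1)$ such that
\begin{equation}\label{barrier}
 W''(U)\ge\tfrac12k^2,\qquad\mathcal L(v-C_1v^2)\le0,\qquad
 (\Delta-k^2)(v+C_1v^2)\ge0\qquad\text{in }\{v<v_0\}.
\end{equation}

Let $\chi$ be smooth, equal to zero on $(-\infty,-1]$ and to one on $[1,\infty)$. Set
\[
 Y_2=\chi(z-m(x))\,U_z,\qquad Y_1=U_z-Y_2,\qquad G_{il}=\langle Y_i,Y_l\rangle.
\]
As $|x|\to\infty$, we have $G_{il}\to\sigma\delta_{il}$ and $\|\nabla Y_i\|\to0$. By Harnack's inequality, $v$ and its derivatives are $O(\beta)$ on $\{|z-m|\le1\}$. The function $\mathcal LY_i$ is supported in this set, so it is $O(\beta)$. For large $|x|$,
\begin{equation}\label{gap}
 \int_\R\bigl(\vartheta_z^2+W''(U)\vartheta^2\bigr)dz\ge c\|\vartheta\|^2
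 \qquad\text{if }\langle\vartheta,Y_1\rangle=\langle\vartheta,Y_2\rangle=0.
\end{equation}
This is a small perturbation of the same inequality for a sum of distant heteroclinics \cite[Lemma~4.8]{LLW}. We decompose each $\psi\in\V$ as
\[
 \psi=\alpha_1(x)Y_1+\alpha_2(x)Y_2+\vartheta,\qquad\langle\vartheta,Y_i\rangle=0.
\]

\begin{lemma}\label{jacobi}
Let $r_j\to\infty$ and $|y_j|\ge4r_j$. Suppose that $\psi_j\in\V$ and
\[
 \|\psi_j\|+r_j\beta\le C\qquad\text{on }B_{2r_j}(y_j).
\]
Then $\|\vartheta_j\|+\sup_z|\vartheta_j|\to0$ uniformly on $B_{r_j}(y_j)$. Along a subsequence, the coefficients of $\psi_j$, evaluated at $y_j+r_jx$, converge uniformly on $B_1$ to some $\alpha\in H^1(B_1;\R^2)$. If $r_j\beta\to0$ uniformly, then $\alpha$ is harmonic. If $\alpha'$ is the limit for a second such sequence, then
\begin{equation}\label{wronskian}
 \sum_{i=1}^2\Div(\alpha_i\nabla\alpha_i'-\alpha_i'\nabla\alpha_i)=0.
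\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$, and $\epsilon$ denotes quantities tending to zero as $j\to\infty$. By \eqref{unit}, the functions $|\psi|$, $|\alpha|$, $|\nabla\alpha|$, $\|\vartheta\|$ and $\|\vartheta_z\|$ are bounded over $B_{7r/4}(y)$.

We first estimate $\nu=\|\vartheta\|$. We have $\mathcal L\vartheta=-\sum_i\Delta\alpha_i\,Y_i-\rho$, where
\[
 \rho=\sum_i(2\nabla\alpha_i\cdot\nabla Y_i+\alpha_i\mathcal LY_i),\qquad
 \|\rho\|\le\epsilon|\nabla\alpha|+C/r.
\]
Orthogonality and \eqref{gap} give
\begin{equation}\label{sub}
 \tfrac12\Delta\nu^2\ge\|\nabla\vartheta\|^2+c\nu^2-\|\rho\|\nu.
\end{equation}
Hence $(-\Delta+c)\nu\le\|\rho\|$ weakly. Let $\Gamma\in L^1(\R^{10})$ be the fundamental solution of $-\Delta+c$. On every ball $B\subset B_{7r/4}(y)$, the maximum principle yields
\begin{equation}\label{yukawa}
 \nu\le\Gamma*(\mathbf 1_B\|\rho\|)+Ce^{-c'\dist(\cdot,\partial B)}.
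\end{equation}
Thus $\nu\to0$ uniformly on $B_{3r/2}(y)$, and $\sup_z\vartheta^2\le2\nu\|\vartheta_z\|\to0$. By \eqref{sub}, the average of $\|\nabla\vartheta\|^2$ over $B_r(y)$ also tends to zero.

Next consider the fluxes $J_i=\langle Y_i,\nabla\psi\rangle-\langle\psi,\nabla Y_i\rangle$. Differentiating the orthogonality relations, we find
\[
 J_i=\sum_lG_{il}\nabla\alpha_l-2\langle\vartheta,\nabla Y_i\rangle+O(\beta^2),\qquad
 \Div J_i=-\langle\psi,\mathcal LY_i\rangle.
\]
Let $P$ lie over $B_{3r/2}(y)$ and in $\{|z-m|\le1\}$. In $\B_{r/4}(P)\cap\{v<v_0\}$, we compare $\pm\psi$ with
\[
 C(v-C_1v^2)+Ce^{-c'r}\sum_{l=1}^{11}\cosh\bigl(k(X_l-P_l)/\sqrt2\bigr),
\]
which is a supersolution by \eqref{barrier}. This gives $|\psi(P)|\le C(\beta+e^{-c'r})$. In the rescaled variables we therefore have, on $B_{3/2}$,
\[
 \sigma\Delta\alpha_i=\Div F_i+H_i,\qquad
 |F_i|\le\epsilon(|\nabla\alpha|+r\nu+1),\qquad
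 |H_i|\le Cr^2\beta(\beta+e^{-c'r}).
\]

Fix $p>10$. For $1\le t<t'\le3/2$, \eqref{yukawa} implies
\[
 \|r\nu\|_{L^p(B_t)}\le\epsilon\|\nabla\alpha\|_{L^p(B_{t'})}+C(t'-t)^{-1}.
\]
The interior Calder\'on--Zygmund estimate then gives
\[
 \|\nabla\alpha\|_{L^p(B_t)}\le\epsilon\|\nabla\alpha\|_{L^p(B_{t'})}+C(t'-t)^{-2}.
\]
The usual iteration over radii bounds $\nabla\alpha$ and $r\nu$ in $L^p(B_{5/4})$. Morrey's embedding gives uniform subconvergence. Moreover $F_i\to0$ in $L^p$, and $H_i\to0$ if $r\beta\to0$. In that case the limit is harmonic.

Finally, the field $\langle\psi,\nabla\psi'\rangle-\langle\psi',\nabla\psi\rangle$ is divergence free. In the original variables it differs from $\sum G_{il}(\alpha_i\nabla\alpha_l'-\alpha_l'\nabla\alpha_i)$ by at most
\[
 C\beta^2+\epsilon(\nu+\nu')+\nu\|\nabla\vartheta'\|+\nu'\|\nabla\vartheta\|.
\]
By the preceding estimates, this error has average $o(1/r)$ over $B_r(y)$. We multiply by $r$, rescale, and obtain \eqref{wronskian}.
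\end{proof}

\subsection{Pointwise decay and the limiting equations}
The next proposition allows us to apply Lemma~\ref{jacobi} with $r_j$ comparable to $|y_j|$.

\begin{proposition}\label{pointwise}
For large $|x|$, we have $\beta+\|\nabla U\|+|\nabla h_i|\le C/|x|$. Moreover $|x|^2a(x)\to16$ as $|x|\to\infty$.
\end{proposition}

\begin{proof}
The function $\lambda=\beta+\|\nabla U\|$ tends to zero at infinity. Suppose $|x_j|\lambda(x_j)\to\infty$. Let $y_j$ maximize $(|x_j|/2-|y-x_j|)\lambda(y)$ over $B_{|x_j|/2}(x_j)$, and put $r_j=1/\lambda(y_j)$. Then $r_j\to\infty$, $r_j/|y_j|\to0$, and $\lambda\le2/r_j$ on $B_{T_jr_j}(y_j)$ for some $T_j\to\infty$. By \eqref{unit}, $|\nabla h_i|\le C/r_j$ on the ball of half that radius.

We claim that $r_j\beta\to0$ uniformly on $B_{Tr_j}(y_j)$ for each $T$. Let $x'$ be a point of this ball, and put $\ell=h_2(x')-h_1(x')$. The $h_i$ have bounded oscillation on $B_{r_j}(x')$. By \eqref{decay}, $v<v_0$ in the cylinder
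\[
 |x-x'|<r_j/2,\qquad|z-m(x')|<\ell/2-C.
\]
There \eqref{barrier} allows us to compare $v+C_1v^2$ with
\[
 Ce^{-k\ell/2}\cosh k(z-m(x'))+Ce^{-c'r_j}\sum_{l=1}^{10}\cosh k(x_l-x_l').
\]
Hence $\beta(x')\le Ca(x')^{1/2}+Ce^{-c'r_j}$. The oscillation bound also gives $r_j^2a(x')\le C\Theta(x',r_j)$. This tends to zero by Proposition~\ref{infinity}(ii), which proves the claim.

By Lemma~\ref{jacobi}, the coefficients of $r_jU_{x_l}$ converge to bounded harmonic functions on $\R^{10}$, that is, to constants. These vanish by \eqref{colmorrey}. Thus $r_j\lambda(y_j)\to0$, a contradiction.

The bound for $\nabla h_i$ follows from \eqref{unit}. It makes the functions $\log(R^2a(Rx))$ locally equicontinuous away from the origin, so the last assertion follows from Proposition~\ref{infinity}(i).
\end{proof}

\begin{lemma}\label{limit}
Let $R_j\to\infty$ and $\psi_j\in\V$, with $\|\psi_j\|(R_jx)$ locally uniformly bounded in $\R^{10}\setminus\{0\}$. Along a subsequence, the coefficients at $R_jx$ converge locally uniformly to a pair $\alpha$, and $\|\psi_j\|(R_jx)\to\sqrt\sigma\,|\alpha(x)|$ locally uniformly. The limit satisfies
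\begin{equation}\label{system}
 \Delta(\alpha_1+\alpha_2)=0,\qquad
 \Bigl(\Delta+\frac{16}{|x|^2}\Bigr)(\alpha_1-\alpha_2)=0.
\end{equation}
For $\psi_j=R_jU_{x_l}$, we have $\alpha_1-\alpha_2=2x_l/(k|x|^2)$.
\end{lemma}

\begin{proof}
Convergence follows from Lemma~\ref{jacobi} and Proposition~\ref{pointwise}. The coefficients of $U_z$ are $(1,1)$, so \eqref{wronskian} gives the first equation.

On the $i$th zero graph, $U_{x_l}=-\partial_lh_i\,U_z$. The coefficients of $R_jU_{x_l}$ are therefore $-R_j\partial_lh_i+o(1)$. By Proposition~\ref{pointwise}, $k(h_2-h_1)(R_jx)-2\log R_j$ converges to $2\log|x|$ plus a constant. This proves the last assertion.

Write \eqref{wronskian} in terms of sums and differences of the components. The sums are harmonic and contribute nothing. Hence $d=\alpha_1-\alpha_2$ and $\eta_l=x_l/|x|^2$ satisfy $\Div(d\nabla\eta_l-\eta_l\nabla d)=0$ for every $l$. Since $\Delta\eta_l=-16|x|^{-2}\eta_l$ and $\sum_lx_l\eta_l=1$, the second equation follows.
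\end{proof}

\section{Symmetry and monotonicity}\label{sec5}

In this section we prove Theorem~\ref{main}. We bound the dimension of $\V$ and deduce axial symmetry. The remaining assertions are then obtained in the two variables $(r,z)$.

\subsection{Axial symmetry}
On spherical harmonics of degree $\ell$, the homogeneous solutions of the two equations in \eqref{system} have degrees
\[
 \ell,\ -8-\ell\qquad\text{and}\qquad-4\pm\sqrt{\ell(\ell+8)},
\]
respectively. Neither $1/4$ nor $-5$ is among these numbers. So no nonzero solution on $\R^{10}\setminus\{0\}$ is bounded by $C|x|^{1/4}$, and none is bounded by $C|x|^{-5}$. Since $\sqrt{20}-4>1/4$, every solution with
\begin{equation}\label{window}
 |\alpha|\le C\bigl(|x|^{1/4}+|x|^{-5}\bigr)
\end{equation}
has the form
\[
 \alpha_1+\alpha_2=c_0,\qquad
 \alpha_1-\alpha_2=\frac{p\cdot x}{|x|^2}+\frac{c_1+c_2\log|x|}{|x|^4}.
\]
These solutions form a space of dimension $13$.

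\begin{proposition}\label{dimension}
We have $\dim\V\le14$.
\end{proposition}

\begin{proof}
We begin with a three-annulus inequality of the kind used by Simon \cite{Simon}. There is a large $T$ such that, for $\gamma\in\{1/4,-5\}$, $\psi\in\V$ and $|x|\ge T^2$,
\begin{equation}\label{three}
 |x|^{-\gamma}\|\psi\|(x)\le\frac12\sup_{|x|/T\le|y|\le T|x|}|y|^{-\gamma}\|\psi\|(y).
\end{equation}
Otherwise we take counterexamples with $T_j\to\infty$, normalize by $\|\psi_j\|(x_j)=1$, and apply Lemma~\ref{limit} with $R_j=|x_j|$. This produces a nonzero solution of \eqref{system} bounded by $C|x|^\gamma$, which is impossible.

Let $\V_0$ consist of those $\psi\in\V$ with $\|\psi\|=O(|x|^{-5})$. Such a field satisfies $\int_{\B_R}\psi^2=O(\log R)$. By stability, $\mathcal L\varphi=0$ has a positive entire solution. The Liouville theorem of Berestycki--Caffarelli--Nirenberg, in the form \cite[Proposition~2.1]{AC}, states that $\psi/\varphi$ is constant whenever $\int_{\B_R}\psi^2=O(R^2)$. Thus $\dim\V_0\le1$. Let $\V'$ be a complement of $\V_0$, and put
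\[
 N_R(\psi)=\sup_{R\le|x|\le TR}\|\psi\|(x).
\]

We claim that, for large $R$, all $\psi\in\V'$ and $|x|\ge T^2$,
\begin{equation}\label{doubling}
 \|\psi\|(x)\le T^5N_R(\psi)\bigl((|x|/R)^{1/4}+(|x|/R)^{-5}\bigr).
\end{equation}
By Proposition~\ref{pointwise}, $\|\psi\|$ is bounded. Hence $|x|^{-1/4}\|\psi\|$ attains its maximum over $\{|x|\ge R\}$, and by \eqref{three} it does so in $\{|x|\le TR\}$. This proves \eqref{doubling} for $|x|\ge R$.

Similarly, the maximum of $|x|^5\|\psi\|$ over $\{T^2\le|x|\le TR\}$ is attained in $\{|x|\le T^3\}$ or in $\{|x|\ge R\}$. Suppose the first case occurs for $R_j\to\infty$ and unit vectors $\psi_j$ of the finite-dimensional space $\V'$. A limit of the $\psi_j$ would then be a nonzero element of $\V'\cap\V_0$. So the second case holds for large $R$, and \eqref{doubling} follows.

In particular $N_R$ is a norm on $\V'$. Let $R_j\to\infty$, and choose Auerbach bases $(\psi_j^i)_i$ of $\V'$, so that
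\[
 N_{R_j}(\psi_j^i)=1,\qquad N_{R_j}\Bigl(\sum_ic_i\psi_j^i\Bigr)\ge\max_i|c_i|.
\]
By \eqref{doubling} and Lemma~\ref{limit}, their coefficients converge to solutions of \eqref{system} satisfying \eqref{window}. The last inequality passes to the limit and shows that these solutions are linearly independent. Therefore $\dim\V'\le13$.
\end{proof}

\begin{proposition}\label{axial}
There is $x_0\in\R^{10}$ such that $U(x,z)$ depends only on $|x-x_0|$ and $z$.
\end{proposition}

\begin{proof}
The set $\mathfrak h=\{K\in\mathfrak k:K\cdot DU\equiv0\}$ is a Lie subalgebra of dimension at least $56-14=42$. It contains no nonzero translation. Indeed, if $p\cdot\nabla U+qU_z\equiv0$, then $q=0$, because $\|\nabla U\|\to0$ and $\|U_z\|^2\to2\sigma$ at infinity. Then $p=0$, because $\mathcal E_\delta$ is nonempty and bounded.

Thus $K\mapsto S$ identifies $\mathfrak h$ with a subalgebra of $\mathfrak{so}(10)$ of codimension at most three. Let $\mathfrak m$ be its orthogonal complement for the Killing form. The kernel of the adjoint action $\mathfrak h\to\mathfrak{so}(\mathfrak m)$ has dimension at least $39$. It is an ideal of $\mathfrak h$ and commutes with $\mathfrak m$, so it is an ideal of the simple algebra $\mathfrak{so}(10)$. Therefore $\mathfrak h$ maps onto $\mathfrak{so}(10)$.

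We can now write its elements as $(Sx+p(S),q(S))$. The map $q$ vanishes on commutators, so $q=0$. The map $p$ is a cocycle, and Whitehead's lemma gives $p(S)=-Sx_0$ for some $x_0$. Hence $U$ is invariant under all rotations about the vertical line through $x_0$.
\end{proof}

\subsection{Monotonicity and reflection symmetry}
We move the axis to $x=0$ and write $U=u(r,z)$. The asymptotic statements of Section~\ref{sec4} are unaffected, and
\[
 u_{rr}+\frac9ru_r+u_{zz}=W'(u).
\]
Fix $\gamma_0\in(0,1)$ such that $W''\ge c>0$ on $\{\gamma_0\le|t|\le1\}$.

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Radial monotonicity.} Multiplying the equation by $u_z$ and integrating in $z$ shows that $r^9\langle u_r,u_z\rangle$ is constant. Hence
\begin{equation}\label{flux}
 \langle u_r,u_z\rangle=0.
\end{equation}
Along the positive $x_1$-axis, $u_r=U_{x_1}$. Since $u_z=Y_1+Y_2$, its coefficients satisfy $\sum_{i,l}G_{il}\alpha_i=0$. Together with Lemma~\ref{limit}, this gives $r\alpha_1\to1/k$ and $r\alpha_2\to-1/k$. By Lemma~\ref{jacobi}, $u_r>0$ on $\{|u|\le\gamma_0\}$ when $r\ge R_0$, for some $R_0$.

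The negative part $\zeta=(u_r)_-$ is Lipschitz on $\R^{11}$, vanishes on the axis, and satisfies $\mathcal L\zeta\ge9r^{-2}\zeta$. For $r>R_0$ it follows that $\Delta\zeta\ge c\zeta$, so $\zeta$ decays exponentially in $r$. With \eqref{decay}, this gives $\zeta\in L^2(\R^{11})$. Testing stability with $\zeta\eta$, we obtain
\[
 9\int r^{-2}\zeta^2\eta^2\le\int\zeta^2|D\eta|^2
\]
for every cutoff $\eta$. Thus $\zeta=0$, and $u_r>0$ for $r>0$ by the strong maximum principle.

\emph{The middle height.} We use Hamiltonian identities, in the spirit of Gui \cite{Gui}. The density $e_0=\frac12u_z^2+W(u)-\frac12u_r^2$ satisfies
\[
 \partial_re_0=\partial_z(u_ru_z)+\frac9ru_r^2.
\]
Let $E_1(r)$ and $E_2(r)$ be its integrals over $\{z<m\}$ and $\{z>m\}$. By Proposition~\ref{pointwise}, $E_i'=O(r^{-2})$, so $E_i=\sigma+O(1/r)$. Also $h_i=O(\log r)$. By \eqref{flux}, \eqref{decay} and \eqref{dist},
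\[
 \frac d{dr}\int_\R ze_0\,dz=\frac9r\int_\R zu_r^2\,dz=O(r^{-3}\log r).
\]
The integrals of $(z-h_i)e_0$ over the two half-lines converge to $\pm\int tg'^2\,dt$. Therefore
\[
 \int_\R ze_0\,dz=h_1E_1+h_2E_2+o(1)=2\sigma m+o(1),
\]
and $m$ has a finite limit. We translate vertically so that this limit is zero.

\emph{Reflection.} We apply the method of moving planes. For $\lambda>0$, put $U^\lambda(x,z)=U(x,2\lambda-z)$ and $w^\lambda=U^\lambda-U$ on $\{z>\lambda\}$. If $w^\lambda$ is negative somewhere, it is negative at a point of
\[
 K_\lambda=\{z>\lambda,\ U\ge-\gamma_0,\ U^\lambda\le\gamma_0\}.
\]
Indeed, where $w^\lambda<0$ outside $K_\lambda$, both $U$ and $U^\lambda$ lie near the same well. If this covered all of $\{w^\lambda<0\}$, the bounded function $(w^\lambda)_-$, extended by zero, would satisfy $\Delta(w^\lambda)_-\ge c(w^\lambda)_-$ on $\R^{11}$ and would vanish.

Suppose $\lambda_j\to\lambda_*\in(0,\infty]$ and $w^{\lambda_j}(P_j)<0$ at points $P_j=(x_j,z_j)\in K_{\lambda_j}$. We claim that $(P_j)$ is bounded. Otherwise $|x_j|\to\infty$ along a subsequence, and $z_j\le h_2+C$. Since $h_1+h_2\to0$, the reflected height $z_j'=2\lambda_j-z_j<z_j$ satisfies $z_j'\ge h_1+2\lambda_j-C$. As $U(x_j,z_j')\le\gamma_0$, it stays within a bounded distance of $h_2$ or of $h_1$.

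In the first case both heights are near $h_2$, where $U_z<0$, and so $w^{\lambda_j}(P_j)>0$. In the second case $\lambda_*<\infty$. If $t$ is a limit of $z_j'-h_1$, then $w^{\lambda_j}(P_j)\to g(t)-g(t-2\lambda_*)>0$. Both cases are contradictory, which proves the claim.

Let $\Lambda=\{\lambda>0:w^\lambda\ge0\}$. This set is closed in $(0,\infty)$, and by the claim it contains all large $\lambda$. If $\lambda_*\in\Lambda$, then $w^{\lambda_*}\not\equiv0$ because $m\to0$. Hence $w^{\lambda_*}>0$, and Hopf's lemma gives $\partial_zw^{\lambda_*}=-2U_z>0$ on $\{z=\lambda_*\}$. These strict inequalities exclude bounded sequences $P_j$ as above, so $\Lambda$ is open.

Thus $\Lambda=(0,\infty)$. It follows that $U_z<0$ and $U(x,-z)\ge U(x,z)$ for $z>0$. The same argument for $U(x,-z)$ gives equality. Finally $h_2=-h_1=h$, and \eqref{height} is a restatement of $r^2a\to16$.
\end{proof}

\end{document}
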